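# The unit ball minimizes volume under a curvature bound in dimensions nine and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Burago and Petrunin asked whether a sphere in $\mathbb R^3$ with principal curvatures in $[-1,1]$ must enclose at least the volume of the unit ball. Counterexamples were found in 2025. We prove that in $\mathbb R^n$, $n\ge 9$, the answer is positive for every closed connected embedded hypersurface, and that the ball is the only minimizer. A body of this kind containing no unit ball is exponentially larger than the unit ball. In $\mathbb R^3$ we obtain a lower bound within a factor $1.76$ of the optimum.

## 1. Introduction

Call a compact domain $\Omega\subset\mathbb R^n$ *admissible* if its boundary $S$ is a connected embedded $C^{1,1}$ hypersurface with all principal curvatures in $[-1,1]$. Write $|\Omega|$ for its volume, $\omega_n$ for the volume of the unit ball, and $\sigma_k$ for the area of the unit $k$-sphere. The question is whether $|\Omega|\ge\omega_n$. Thin spherical shells show that connectedness of $S$ is needed.

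**Known results.**

- For $n=2$, $\Omega$ contains a unit disc (Pestov–Ionin [8]).
- For $n\ge3$, $\Omega$ contains a ball of radius $2/\sqrt3-1\approx0.155$, and this radius is optimal (Lagunov [6]). If $S$ is a sphere, $\Omega$ contains a ball of radius $\sqrt{3/2}-1\approx0.225$ (Lagunov–Fet [7]). The only general volume bounds I know are the volumes of these balls, which are exponentially smaller than $\omega_n$.
- Burago and Petrunin asked the question for spheres in $\mathbb R^3$ [9]. The answer is positive for star-shaped spheres (Tao, see [9]) and for spheres in an open ball of radius $2$ (Qiu [10]). In general it is negative: Qiu [11] and Bolan [3] verified an example of volume about $3.70$, based on ideas of Lagunov, Petrunin and Matveev.
- Surfaces of even positive genus can enclose volume arbitrarily close to $c=2\pi(2-1/\sqrt3)(\sqrt3-\pi/2)\approx1.441$. Qiu [11] conjectures that this is optimal.

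**New results.**

**Theorem A.** *If $n\ge9$, every admissible $\Omega\subset\mathbb R^n$ satisfies $|\Omega|\ge\omega_n$, with equality only for unit balls.*

By Lagunov's examples, this cannot be proved by inscribing a unit ball. It follows at once from part (ii) of the next theorem. Put
$$m=n-2,\qquad C_n=\int_0^{\pi/2}\sin^m\theta\,d\theta=\frac{\sigma_{n-1}}{2\sigma_m},\qquad \phi(\theta)=3(2\sin\theta)^m .$$

**Theorem B.** *Let $n\ge3$, and let $\Omega\subset\mathbb R^n$ be admissible and contain no unit ball.*

*(i) We have*
$$\frac{|\Omega|}{\omega_n}\ \ge\ \frac1{C_n}\int_0^{\pi/6}(\sec^n\theta-1)\,\phi(\theta)\,d\theta\ \ge\ \sqrt{\frac6{\pi n}}\left(\Big(\frac2{\sqrt3}\Big)^{n-2}-1\right).$$

*(ii) If $n\ge9$, then $|\Omega|\ge1.02\,\omega_n$.*

Evaluating the integral for $n=3$ gives the following bound, which exceeds $c/1.76$. Lagunov's inscribed ball gives $0.0155$.

**Corollary C.** *Every admissible $\Omega\subset\mathbb R^3$ has $|\Omega|\ge(3\sqrt3-5)\,\omega_3>0.821$.*

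Section 6 shows that the conclusion of Theorem A fails for $n=4$, as it does for $n=3$. I do not settle the dimensions $5\le n\le8$, the case of spheres in $\mathbb R^4$, or Qiu's conjecture.

**Method.** Lagunov showed that the medial axis of $\Omega$ has triple points; see also [1]. We show that the set of triple points is large. We put a measure on the medial axis and prove that its total mass is at least $\sigma_{n-1}$ (Section 3). We then prove a spherical isoperimetric inequality for this measure, adapting Almgren's variational method [2] (Section 4). Modulo $2$, the triple set is the boundary of the medial axis, so its $m$-dimensional measure is at least $(2/\sqrt3)^m\sigma_m$. A flux estimate, in the spirit of Rogers' packing bound [12], converts this into volume (Section 5).

## 2. The medial axis

In Sections 2–5, $\Omega$ is as in Theorem B, so its inradius is less than $1$.

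### 2.1. General position

By approximation, it suffices to prove Theorem B under two further assumptions:

1. $S$ is smooth and its principal curvatures lie in $(-1,1)$.
2. For each interior point of $\Omega$, its nearest points on $S$ are affinely independent.

For the first, mollify the signed distance function, take its zero set, and dilate slightly.

For the second, perturb a defining function of $S$ by a small polynomial $Q$ of degree at most $2n+3$. Such polynomials realize arbitrary $1$-jets at any $n+2$ distinct points. If assumption 2 fails, some sphere is tangent to the perturbed hypersurface at a minimal affinely dependent set $x_0,\dots,x_k$, where $3\le k\le n+1$. Then $x_0$ lies on the $(k-2)$-sphere through $x_1,\dots,x_k$. These configurations of a sphere and $k+1$ points form a manifold of dimension
$$(n+1)+k(n-1)+(k-2)=n(k+1)-1.$$
Tangency imposes $n(k+1)$ independent affine conditions on $Q$. Hence the bad polynomials form a null set.

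### 2.2. Sheets

Let $\nu$ be the outward unit normal and let $\kappa_1,\dots,\kappa_{n-1}$ be the eigenvalues of $d\nu$. The map
$$E(x,t)=x+(1-t)\nu(x),\qquad (x,t)\in S\times[0,2],$$
is a local diffeomorphism with Jacobian $J(x,t)=\prod_k(1+(1-t)\kappa_k)$. Note that
$$t^{1-n}J(x,t)=\prod_k\Big(\frac{1+\kappa_k}{t}-\kappa_k\Big)\quad\text{is decreasing in }t. \tag{1}$$

A *sheet* is a local inverse $y\mapsto(x_i(y),f_i(y))$ of $E$. Put $q_i=E(x_i,0)$ and $N_i=\nabla f_i=-\nu(x_i)$. Then
$$y-q_i=f_iN_i,\qquad dq_i=I-\nabla^2(f_i^2/2)\ \ge0. \tag{2}$$
Indeed, the eigenvalues of $dq_i$ are $0$ and $(1+\kappa_k)/(1+(1-f_i)\kappa_k)$.

Let $U$ be $\Omega$ together with a thin open outer collar. On $U$ define
$$f=1+\text{signed distance to }S,$$
the distance being positive inside. Thus $1\le f<2$ on $\Omega$. Each $y\in U$ has finitely many nearest points on $S$. We call the corresponding sheets *active* at $y$. Near $y$ we have $f=\min f_i$, the minimum being over these sheets.

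The *medial axis* $M$ is the compact set of points with at least two active sheets. The points with exactly two form the *faces*, and the points with exactly three form the *triple set* $\Gamma$.

By assumption 2, the differences $f_i-f_1$, $i\ne1$, of the active sheets are part of a local coordinate system. So $M$ is locally the union of the smooth hypersurfaces with corners $\{f_i=f_j=f\}$. Three of these meet along the $m$-manifold $\Gamma$, and points with four or more active sheets form strata of lower dimension. In particular, $M$ and $\Gamma$ have finite measure in their dimensions, and
$$\partial M=\Gamma\pmod 2. \tag{3}$$

On a face with active sheets $1,2$, put
$$a=\tfrac12|q_1-q_2|,\qquad V=y-\tfrac12(q_1+q_2).$$
The face is normal to $q_1-q_2$. Therefore
$$V=\nabla^M(f^2/2),\qquad |V|^2=f^2-a^2, \tag{4}$$
and the orthogonal projection from its tangent space to $N_i^\perp$ has Jacobian $a/f$.

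The next lemma goes back to Lagunov [6]. We include a proof.

**Lemma 1.** *Distinct sheets active at the same point satisfy $|q_i-q_j|\ge2$. Hence $a\ge1$ on faces, and $f\ge2/\sqrt3$ wherever three or more sheets are active.*

*Proof.* Consider
$$X=\{(x_1,x_2,t)\in S\times S\times[1,2]:\ x_1\ne x_2,\ E(x_1,t)=E(x_2,t)\}.$$
This set is compact because $E$ is locally injective, and it has no points with $t=1$. Its part with $t<2$ is a smooth manifold, locally identified with a hypersurface $\{f_1=f_2\}$. The definitions of $a$ and $V$ make sense on it, and (4) holds with $t$ in place of $f$.

Differentiating along $V$ and using (2), we get
$$V(t^2)=2|V|^2,\qquad V(|V|^2)=2|V|^2-\langle(dq_1+dq_2)V,V\rangle\le2|V|^2.$$
So neither $t$ nor $a$ increases along the flow of $-V$, and this flow exists for all positive time. If it starts at a point with $a=a_0<1$, then $|V|^2\ge1-a_0^2$ for all time. This forces $t^2\to-\infty$, which is impossible.

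The last assertion holds because the active $q_i$ lie on a sphere of radius $f$, and a triangle with all sides at least $2$ has circumradius at least $2/\sqrt3$. ∎

### 2.3. A retraction and a measure

For $x\in S$, let $\tau(x)-1$ be the radius of the largest ball in $\Omega$ touching $S$ at $x$. Put $\rho(x)=E(x,\tau(x))$. For $t\ge1$, the sheet through $(x,t)$ is active exactly when $t\le\tau(x)$, and it is the only active sheet when $t<\tau(x)$. Maximality gives $\rho(x)\in M$.

Call this sheet $1$, and let $j$ be another sheet active at $\rho(x)$. Along normal lines, $f_1-f_j$ has derivative $1-\langle N_1,N_j\rangle>0$ near $\rho(x)$. It therefore vanishes at a time $\tau_j$ depending smoothly on the line, and locally $\tau=\min_j\tau_j$. Thus $\tau$ is Lipschitz. Setting $\rho(y)=\rho(x_i(y))$ for any active sheet $i$ extends $\rho$ to a locally Lipschitz retraction $U\to M$.

Define a measure on $M$, carried by the faces, by
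$$d\mu=a f^{-n}\,d\mathcal H^{n-1}.$$

**Lemma 2.** *(a) We have*
$$|\Omega|\ge\frac2n\int_M(f^n-1)\,d\mu.$$

*(b) Let $W$ be an $(n-1)$-rectifiable set and let $\Phi:W\to U$ be Lipschitz. Then*
$$\mu\big(\rho(\Phi(W))\big)\le\int_W f(\Phi)^{1-n}\max_i\big|N_i\wedge\partial_1\Phi\wedge\dots\wedge\partial_{n-1}\Phi\big|.$$
*The derivatives are taken in an orthonormal tangent frame of $W$, and the maximum is over the sheets active at the image point.*

*Proof.* Over the faces, $\rho|_S$ is a smooth double covering. Projecting its differential to $\nu^\perp$ shows that its Jacobian is $J(x,\tau)\,\tau/a$. Hence it pulls $\mu$ back to $\tau^{1-n}J(x,\tau)\,dx$.

The map $E$ is injective on $\{1\le t<\tau(x)\}$. So (1) gives
$$|\Omega|\ge\int_S\int_1^{\tau}J(x,t)\,dt\,dx\ge\int_S\frac{\tau^n-1}{n}\,\tau^{1-n}J(x,\tau)\,dx,$$
which proves (a).

For (b), recall that two Lipschitz maps have the same tangential differential almost everywhere on the set where they agree. We may therefore compute the differential of $\rho\circ\Phi$ as that of $\rho|_S\circ x_i\circ\Phi$, with $i$ active. The Jacobian of $x_i\circ\Phi$ is $|N_i\wedge\partial_1\Phi\wedge\dots\wedge\partial_{n-1}\Phi|/J(x_i,f)$. Now apply (1), with $f\le\tau$, and the area formula. ∎

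## 3. The medial axis has large measure

**Proposition 3.** $\mu(M)\ge\sigma_{n-1}$.

*Proof.* For $u\in\mathbb R^n$, define
$$h(u)=\max_{p\in M}\big(\langle p,u\rangle-f(p)|u|\big).$$
Fix a unit vector $u$ and a maximizing point $p$.

*Step 1: $p$ lies on a face, and $u$ is one of its two active gradients.* The one-sided derivative of $\langle\cdot,u\rangle-f$ at $p$ in a direction $e$ is
$$L(e)=\max_i\langle u-N_i,e\rangle .$$
If two indices attain this maximum, then $e$ is the initial velocity of a curve in $M$, by the local description in §2.2. In that case $L(e)\le0$.

Suppose that two active gradients $N_1,N_2$ both differ from $u$. Move $e$ along the broken line from $-N_1$ to $u$ to $-N_2$. We have $\langle u-N_1,e\rangle>0$ on the first segment and $\langle u-N_2,e\rangle>0$ on the second, so $L>0$ throughout. The unique maximizing index is $1$ at the start and $2$ at the end. Hence there is a tie somewhere, a contradiction.

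The active gradients are distinct. So there are exactly two, and we may assume $N_1=u$. Put $q=q_1(p)=p-f(p)u$. Then $h(u)=\langle q,u\rangle$.

*Step 2: $p$ is a maximizer for no other unit vector.* By (2), the function $f_1(y)^2-|y-q|^2$ is concave near $p$. It vanishes at $p$ together with its gradient, so $f_1(y)\le|y-q|$ near $p$.

The ray from $q$ in direction $u$ crosses the face transversally at $p$. For a unit vector $u'$ near $u$, the ray from $q$ in direction $u'$ therefore meets the face at a point $p'$ near $p$, and
$$h(u')\ge\langle p',u'\rangle-|p'-q|=\langle q,u'\rangle .$$
Thus the continuous homogeneous function $h$ is locally supported from below by a linear function at every nonzero point. It is therefore convex on segments avoiding $0$, and by continuity on all segments. Consequently $h(u')\ge\langle q,u'\rangle$ for all $u'$. For a unit vector $u'\ne u$ this gives
$$h(u')\ge\langle p,u'\rangle-f(p)\langle u,u'\rangle>\langle p,u'\rangle-f(p),$$
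as claimed.

*Step 3: the Jacobian.* The function $\langle\cdot,u\rangle-f_1$ has zero gradient in $\mathbb R^n$ at $p$, and its restriction to the face has a maximum there. Hence $\nabla^2f_1\ge0$ on the tangent space of the face. The transversal vector $u$ lies in the kernel of $\nabla^2f_1$. Together with (2), this gives
$$0\le\nabla^2f_1(p)\le f(p)^{-1}I.$$
The differential of $N_1$ factors through the projection to $u^\perp$. So $N_1$, as a map from the face to the unit sphere, has Jacobian at most $(a/f)f^{1-n}$ at $p$. This is the density of $\mu$.

The compact set of pairs $(p,u)$, with $p$ a maximizer for the unit vector $u$, projects onto the sphere and injectively into $M$. The area formula finishes the proof. ∎

## 4. An isoperimetric inequality

We use flat chains with coefficients in $\mathbb Z/2$; see [5] and [4, 4.2.26]. Those of finite mass are rectifiable and can be identified with rectifiable sets. Chains supported in $\Omega$ with bounded mass and boundary mass form a compact family in the flat topology. Mass with a continuous positive weight is lower semicontinuous.

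Let $\mathcal C$ be the class of $(n-1)$-chains with compact support in $U$, finite mass, and finite boundary mass. For $D\in\mathcal C$ put
$$P(D)=\int_{\partial D}f^{-m}\,d\mathcal H^m,\qquad G(D)=\mu(\rho_\#D).$$
The weight in $P$ comes from the metric $|dy|/f$, which is the quasihyperbolic metric of the immersed unit neighbourhood of $\Omega$.

**Proposition 4.** *If $D\in\mathcal C$ and $G(D)\ge\frac12\sigma_{n-1}$, then $P(D)\ge\sigma_m$.*

We need the Fenchel–Willmore–Chen inequality without smoothness assumptions.

**Lemma 5.** *Let $Z\subset\mathbb R^{m+2}$ be a bounded $m$-rectifiable set of finite positive measure. Suppose there is a bounded vector field $H$ with $\int_Z\operatorname{div}_Z\eta=-\int_Z\langle H,\eta\rangle$ for all smooth $\eta$. Then*
$$\int_Z|H/m|^m\ge\sigma_m.$$

*Proof.* By the monotonicity formula, $Z$ differs by a null set from the compact support of $\mathcal H^m|_Z$. Replace $Z$ by that support.

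For integral varifolds with bounded mean curvature, Santilli [13, Theorem 1.3 and Corollary 1.4] proves the following. The generalized unit normal bundle of $Z$ carries, almost everywhere, an $m$-dimensional second fundamental form $Q(z,u)$. In our sign convention its trace is $-\langle H(z),u\rangle$. For every Borel subset $B$ of this bundle, with fibres $B_z$,
$$\int_{S^{n-1}}\#\{z:(z,u)\in B\}\,du=\int_Z\int_{B_z}|\det Q(z,u)|\,d\mathcal H^1(u)\,d\mathcal H^m(z).$$

Let $B$ consist of the pairs for which $z$ maximizes $\langle\cdot,u\rangle$ on $Z$. The left side is at least $\sigma_{n-1}$. On $B$ we have $Q\ge0$, so $\det Q\le(\langle-H,u\rangle_+/m)^m$. For almost every $z$, the fibre $B_z$ lies in the unit circle normal to $Z$. Hence
$$\sigma_{n-1}\le2C_n\int_Z|H/m|^m,$$
which is the assertion. ∎

*Proof of Proposition 4.* Define an increasing function $\Psi$ on $[0,\sigma_m]$ by
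$$\Psi(\sigma_m\sin^m\alpha)=\sigma_m\int_0^\alpha\sin^m\theta\,d\theta,\qquad0\le\alpha\le\pi/2.$$
It gives the area of a spherical cap in terms of its perimeter. We have $\Psi'=(\tan\alpha)/m$ and $\Psi(\sigma_m)=\frac12\sigma_{n-1}$.

Suppose $D_0$ is a counterexample. Put $P_0=P(D_0)<\sigma_m$, and choose $\lambda>1$ with $G(D_0)>\lambda\Psi(P_0)$. We maximize
$$G(D)-\lambda\Psi(P(D))\qquad\text{over }D\in\mathcal C\text{ with }P(D)\le P_0. \tag{5}$$

*Step 1: a maximizer exists.* On the outer collar, in the coordinates $(x,t)$, the metric $f^{-2}|dy|^2$ equals
$$t^{-2}dt^2+\big|\big(t^{-1}(I+d\nu)-d\nu\big)dx\big|^2 .$$
The second term decreases with $t$, as in (1). So the normal retraction $U\to\Omega$ does not increase $P$. It does not change $\rho_\#D$. We may therefore take a maximizing sequence supported in $\Omega$.

Since $f<2$, the boundary masses are bounded. Replace each $D$ by the sum of $\rho_\#D$ and the chain swept out by $\partial D$ under the linear homotopy from the identity to $\rho$. This changes neither $\partial D$ nor $\rho_\#D$, and it makes the masses bounded too. A subsequence now converges in the flat topology.

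The functional $G$ is subadditive and bounded by a constant times mass. It vanishes on boundaries of $n$-chains in $U$, because $M$ has zero volume. Thus $G$ is continuous under this convergence. Since $P$ is lower semicontinuous, the limit $D$ maximizes (5). In particular, $G(D)>0$.

*Step 2: $Z=\partial D$ is nonzero.* This is where we use that $S$ is connected. Every point of $\mathbb R^n\setminus M$ is joined to $S$ by a segment avoiding $M$, so $\mathbb R^n\setminus M$ is connected.

If $Z=0$, then $\rho_\#D$ is a cycle supported in $M$. It bounds a compactly supported $n$-chain in $\mathbb R^n$. By the constancy theorem, that chain has constant multiplicity on $\mathbb R^n\setminus M$, so it is zero. Then $G(D)=0$, a contradiction.

We can therefore write $P(D)=\sigma_m\sin^m\alpha$ with $0<\alpha<\pi/2$. Put $k=\lambda^{-1}\cot\alpha$.

*Step 3: the first variation.* Let $\eta$ be a smooth vector field. For small $s\ge0$, put
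$$\Phi(s,z)=z+s\,f(z)^m\eta(z),\qquad B_s=\Phi_\#([0,s]\times Z),\qquad D_s=D+B_s .$$
The map $\Phi(s,\cdot)$ is bi-Lipschitz on $Z$, and $\partial D_s=\Phi(s,Z)$.

At almost every $z\in Z$, all active gradients have the same tangential part, namely $\nabla^Zf$. Let $\partial_\eta f=\min_i\langle N_i,\eta\rangle$ be the one-sided derivative, and put
$$b=\partial_\eta f-\langle\nabla^Zf,\eta\rangle .$$
For each active sheet attaining the minimum, $b=\langle N_i^\perp,\eta^\perp\rangle$, where $\perp$ now denotes the component normal to $Z$. In particular, $|b|\le|\eta|$. By dominated convergence, the right derivative of $P(D_s)$ at $s=0$ is
$$P'=\int_Z\Big(f^{-m}\operatorname{div}_Z(f^m\eta)-\frac mf\,\partial_\eta f\Big)=\int_Z\Big(\operatorname{div}_Z\eta-\frac{mb}f\Big). \tag{6}$$

Next apply Lemma 2(b) to $\Phi$. Suppose a sheet is active at $\Phi(s_j,z)$ for a sequence $s_j\downarrow0$. Then it is active at $z$ and attains the minimum defining $\partial_\eta f$. Along such a sequence, its term in the integrand tends to
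$$f^{1-n}f^m\,|N_i^\perp\wedge\eta^\perp|\le f^{-1}\sqrt{|\eta|^2-b^2}.$$
The integrand is bounded, so Fatou's lemma gives
$$G':=\limsup_{s\downarrow0}\frac{G(B_s)}s\le\int_Z\frac{\sqrt{|\eta|^2-b^2}}f. \tag{7}$$

We claim that $P'+mkG'\ge0$. This is clear if $P'\ge0$. If $P'<0$, then $D_s$ is a competitor in (5) for small $s$. Since $G(D_s)\ge G(D)-G(B_s)$, maximality gives $G'+\lambda\Psi'(P(D))P'\ge0$, which is the claim.

Combining the claim with (6), (7) and the Cauchy–Schwarz inequality, we obtain
$$-\int_Z\operatorname{div}_Z\eta\le\int_Z\frac mf\Big(-b+k\sqrt{|\eta|^2-b^2}\Big)\le m\sqrt{1+k^2}\int_Z\frac{|\eta|}f .$$
This holds for every $\eta$. Thus $Z$ has a generalized mean curvature vector with $|H|\le m\sqrt{1+k^2}/f$. Lemma 5 now yields
$$\sigma_m\le(1+k^2)^{m/2}P(D)<(1+\cot^2\alpha)^{m/2}\,\sigma_m\sin^m\alpha=\sigma_m,$$
a contradiction. ∎

Apply Propositions 3 and 4 to $D=M$. By (3) and Lemma 1,
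$$\mathcal H^m(\Gamma)\ge(2/\sqrt3)^m\sigma_m. \tag{8}$$

## 5. Proof of Theorem B

On $M$, put
$$\vartheta=\arccos(1/f),\qquad g=\tan\vartheta=\sqrt{f^2-1}.$$
By (4) and Lemma 1, on the faces we have $|V|\le g$ and $\nabla^Mg=V/g$. Every point of $M$ with $\vartheta<\pi/6$ lies on a face.

Let $v(\theta)=\sec^n\theta-1$. Since $n\omega_n=2C_n\sigma_m$, Lemma 2(a) reads
$$\frac{|\Omega|}{\omega_n}\ge\frac1{C_n\sigma_m}\int_Mv(\vartheta)\,d\mu. \tag{9}$$

**Lemma 6.** *If $w\ge0$ and $w(\theta)\cos^n\theta$ is nondecreasing on $[0,\pi/2)$, then*
$$\int_Mw(\vartheta)\,d\mu\ge\sigma_m\int_0^{\pi/6}w\phi\,d\theta .$$

*Proof.* Write $w(\theta)\cos^n\theta=F(\tan\theta)$. By approximation from below, we may assume that $F$ is smooth. The function
$$\psi(g)=\int_0^1F(gs)s^m\,ds$$
is nonnegative and nondecreasing, and $(n-1)\psi+g\psi'=F$. By (2), $\operatorname{div}_MV\le n-1$. Hence on each face
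$$\operatorname{div}_M(\psi(g)V)\le(n-1)\psi+\psi'\,|V|^2/g\le F(g). \tag{10}$$

We compute the flux at $p\in\Gamma$. The plane of the triangle $q_1q_2q_3$ is parallel to the normal space of $\Gamma$, and $p$ projects to its circumcentre. The outward conormal of the face $\{f_1=f_2\le f_3\}$ is parallel to this plane, is perpendicular to $q_1q_2$, and points to the side containing $q_3$. Its inner product with $V$ is therefore the signed distance from the circumcentre to the side $q_1q_2$.

By Carnot's theorem, the three signed distances sum to $R+r$, where $R$ is the circumradius and $r$ the inradius. The side lengths $\ell_i$ are at least $2$, so
$$Rr=\frac{\ell_1\ell_2\ell_3}{2(\ell_1+\ell_2+\ell_3)}\ge\frac23 .$$
Since $R\ge2r$,
$$(R+r)^2=\tfrac92Rr+(R-2r)(R-\tfrac r2)\ge3.$$

Now integrate (10) over the faces. Using $a\ge1$, the bound $g\ge1/\sqrt3$ on $\Gamma$, and (8), we get
$$\int_Mw\,d\mu\ge\int_MF(g)\,d\mathcal H^{n-1}\ge\sqrt3\,\psi(1/\sqrt3)\,\mathcal H^m(\Gamma)\ge3\cdot2^m\sigma_m\int_0^{1/\sqrt3}F(g)g^m\,dg .$$
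Substituting $g=\tan\theta$ gives the result. ∎

**Proof of (i).** The first inequality follows from (9) and Lemma 6 with $w=v$. For the second, note that
$$\int_0^{\pi/6}\phi\sec^n\theta\,d\theta=\frac{\sqrt3}{n-1}\Big(\frac2{\sqrt3}\Big)^m,\qquad\int_0^{\pi/6}\phi\,d\theta\le\frac2{\sqrt3}\int_0^{\pi/6}\phi\cos\theta\,d\theta=\frac{\sqrt3}{n-1}.$$
Finally, $(n-1)C_n=n\int_0^{\pi/2}\cos^n\theta\,d\theta\le\sqrt{\pi n/2}$, because $\cos\theta\le e^{-\theta^2/2}$ on this interval. ∎

**Proof of (ii).** We also apply Proposition 4 to sublevel sets of $\vartheta$. Let $\theta_*$ be a median of $\vartheta$ with respect to $\mu$. By Proposition 3, both $\{\vartheta\le\theta_*\}$ and $\{\vartheta\ge\theta_*\}$ have measure at least $\frac12\sigma_{n-1}=C_n\sigma_m$.

Let $\theta$ be a regular value with $\theta_*<\theta<\pi/6$. Then $\{\vartheta\le\theta\}$ is a compact hypersurface with boundary $\{\vartheta=\theta\}$, so Proposition 4 gives
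$$\int_{\{\vartheta=\theta\}}f^{-m}\,d\mathcal H^m\ge\sigma_m .$$
Since $|\nabla^M\vartheta|\le f^{-2}$ and $a\ge1$, we have $d\mu\ge f^{-m}|\nabla^M\vartheta|\,d\mathcal H^{n-1}$. The coarea formula therefore gives
$$\vartheta_\#\mu\ge\sigma_m\,d\theta\quad\text{on }\{\theta_*<\theta<\pi/6\}. \tag{11}$$

Put $\theta_0=\arctan\frac15$ and $\theta_1=\arctan\frac12$. Let $\chi$ equal $1$ on $[\theta_0,\theta_1]$, equal $\phi$ on $(\theta_1,\pi/6]$, and vanish elsewhere. Write $v_*=v(\theta_*)$.

Estimate the integral of $(v-v_*)_+$ over $\{\vartheta\le\theta_1\}$ by (11). Estimate the rest by Lemma 6 with $w=(v-v_*)_+\mathbf 1_{\{\theta>\theta_1\}}$, for which $w\cos^n\theta$ is nondecreasing. This gives
$$\frac1{\sigma_m}\int_Mv\,d\mu\ \ge\ C_nv_*+\frac1{\sigma_m}\int_M(v-v_*)_+\,d\mu\ \ge\ C_nv_*+\int(v-v_*)_+\chi\,d\theta. \tag{12}$$

We claim that for all $n\ge9$,
$$\int\chi\,d\theta<0.4,\qquad\int v\chi\,d\theta>0.468. \tag{13}$$
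The first integral decreases with $n$, since $2\sin\theta\le1$. The second increases with $n$: the function $v$ increases with $n$, and on $[\theta_1,\pi/6]$ we have $2\tan\theta\ge1$ and
$$v\phi=3(2\tan\theta)^m\sec^2\theta\,(1-\cos^n\theta).$$
So it suffices to check $n=9$.

We have $\theta_1-\theta_0=\arctan\frac3{11}<0.267$ and $\pi/6-\theta_1<0.06$. The function $\phi$ is convex on $[\theta_1,\pi/6]$, with endpoint values $3(4/5)^{7/2}<1.4$ and $3$. Hence
$$\int\chi<0.267+0.06\cdot2.2<0.4.$$
Also, using $(1+g^2)^{7/2}\ge1+\frac72g^2+\frac{35}8g^4$,
$$\int\chi\sec^9\theta\,d\theta=\int_{1/5}^{1/2}(1+g^2)^{7/2}dg+384\int_{1/2}^{1/\sqrt3}g^7dg>0.463+0.405.$$
This proves (13).

Let $\gamma=C_n/C_9\le1$. Since $C_9=16/35>0.4$, we have $C_n\ge\gamma\int\chi$. So the right side of (12) is at least
$$\gamma\int\big(v_*+(v-v_*)_+\big)\chi\ge\gamma\int v\chi .$$
By (9) and (13),
$$\frac{|\Omega|}{\omega_n}\ge\frac{35}{16}\cdot0.468>1.02 .$$
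This completes the proofs of Theorems A and B. ∎

## 6. Examples, and failure in dimension four

We adapt Lagunov's fishbowl, with the proportions used in [11], to dimension $n$. Use the coordinates $r=|(y_1,\dots,y_{n-1})|$ and $z=y_n$. In the $(r,z)$-plane, let $T$ be the curvilinear triangle between the unit circles centred at $(2,1)$, $(2,-1)$ and $(2-\sqrt3,0)$. Its area is $\sqrt3-\pi/2$ and its centroid is $(2-1/\sqrt3,0)$.

**Proposition 7.** *For every $n\ge3$ there are admissible bodies that contain no unit ball and have volume arbitrarily close to $\sigma_m\int_Tr^m\,dr\,dz$.*

*Proof.* Attach three curves to the cusps of $T$. The middle one runs horizontally from $(2,0)$ to $(10,0)$. The other two follow the circles centred at $(2,\pm1)$ through $(1,\pm1)$ to $(2,\pm2)$, and then run horizontally to $(10,\pm2)$. Continue all three along right semicircles centred at $(10,4)$, and then horizontally back to the axis.

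Rotate this figure about the axis. The complement of the result has three components: two layers of width $2$, and a remaining region, which is connected through the central opening.

Now insert two necks, with vertical axes at $r=5$ on opposite sides of the main axis. One joins the sheets $z=0$ and $z=2$, and the other joins the sheets $z=0$ and $z=-2$. Each neck replaces two flat discs of radius $2$ by a rotated unit semicircle with waist radius $1$. The resulting compact set $K$ is connected and has connected complement.

Count both sides of each thin sheet. The boundary of $K$ is then a closed immersed $C^{1,1}$ hypersurface. Its principal curvatures lie in $[-1,1]$, because each profile has curvature at most $1$ and is horizontal wherever its distance from its axis is less than $1$. At each point, the tangent open unit ball on the outer side misses $K$.

For small $\varepsilon$, the $\varepsilon$-neighbourhood of $K$ therefore has embedded $C^{1,1}$ boundary with curvatures at most $1/(1-\varepsilon)$ in absolute value. This boundary is connected, since the neighbourhood and its complement are both connected. Dilate by $1/(1-\varepsilon)$ and let $\varepsilon\to0$. The volume tends to $|K|=\sigma_m\int_Tr^m$, and the inradius tends to $2/\sqrt3-1$. ∎

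For $n=3$ the limiting volume is $c$. For $n=4$, note that $T$ has threefold symmetry and lies within distance $1/\sqrt3$ of its centroid. The variance of $r$ on $T$ is thus at most $1/6$, and the limiting volume is at most
$$4\pi\Big(\sqrt3-\frac\pi2\Big)\Big(\big(2-\tfrac1{\sqrt3}\big)^2+\tfrac16\Big)<4.5<\frac{\pi^2}2=\omega_4 .$$
So the conclusion of Theorem A fails in $\mathbb R^4$. For $n\ge5$ these examples are larger than the unit ball, and I expect Theorem A to hold in all those dimensions.

Since $r\le2$ on $T$, the examples also show that exponential growth is the correct order in Theorem B. The infimum of $|\Omega|/\omega_n$ over admissible bodies containing no unit ball lies between $(2/\sqrt3-o(1))^n$ and $(2+o(1))^n$.
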